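\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}

\title{Non-collapsed Ricci limit spaces have no local characterization}
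\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge5$ we construct two $\RCD(n-1,n)$ spaces which are locally isometric and bi-Lipschitz homeomorphic, and of which exactly one is a non-collapsed Ricci limit space. For $n\ge 6$ we also find a flat orbifold which is not a non-collapsed Ricci limit space, although it has a double cover which is a non-collapsed limit of Ricci-flat manifolds.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{CC97} Cheeger and Colding began the systematic study of Gromov-Hausdorff limits of Riemannian manifolds $(M_i^n,g_i)$ with
\begin{equation}\label{eq:ric}
\Ric_{g_i}\ge K,
\end{equation}
where $n$ and $K$ do not depend on $i$. Such a limit is called a \emph{non-collapsed Ricci limit space} when its Hausdorff dimension is $n$. This definition refers to an approximating sequence, and it is a basic problem to recognize these spaces from their own geometry.

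The main necessary condition comes from the synthetic theory of Ricci curvature. With its Hausdorff measure $\HH^n$, a non-collapsed Ricci limit space is a \emph{non-collapsed $\RCD(K,n)$ space} in the sense of De Philippis-Gigli \cite{DG}. The converse fails. Limit spaces have no boundary \cite{CC97}, and De Philippis, Mondino and Topping observed that the cone over $\RP^2$ is not a non-collapsed limit, because three-dimensional ones are topological manifolds by Simon and Simon-Topping \cite{Simon,ST}. See \cite{KM} for this example, and \cite{Gigli,Topping} for the question of how the two classes are related. It is also folklore that the cone over a smooth closed manifold can only be a non-collapsed limit if the manifold bounds; compare the notion of Ricci closability of Colding-Naber \cite{CN}.

Each of these obstructions is visible in an arbitrarily small neighbourhood of one point, and the $\RCD$ condition itself passes from local to global \cite{EKS,CM}. One may therefore hope to characterize non-collapsed Ricci limit spaces by adding to the $\RCD$ condition some requirements on the tangent cones, on the geometry of small balls, or on the topology. We show that this is impossible in dimension at least five.

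Two compact metric spaces are called \emph{locally isometric} if there is $R>0$ such that every ball of radius $R$ in either space is isometric, with its center, to a ball of radius $R$ in the other.

\begin{thmA}[Being a Ricci limit is not a local property]\label{thm:A}
For every $n\ge5$ there are compact non-collapsed $\RCD(n-1,n)$ spaces $X_+$ and $X_-$ with the following properties.
\begin{enumerate}
\item $X_+$ and $X_-$ are locally isometric and bi-Lipschitz homeomorphic, and $\HH^n(X_+)=\HH^n(X_-)$.
\item $X_+$ is a Gromov-Hausdorff limit of closed Riemannian $n$-manifolds with $\Ric\ge n-1$.
\item There is no $K\in\R$ for which $X_-$ is a Gromov-Hausdorff limit of complete Riemannian $n$-manifolds with $\Ric\ge K$.
\end{enumerate}
\end{thmA}

Thus $X_-$ satisfies every local theorem, known or not, about non-collapsed Ricci limit spaces, and also every topological one. The following is an immediate consequence.

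\begin{corA}[No local characterization]\label{cor:B}
Let $n\ge5$, and let $\mathcal C$ be a class of compact metric spaces containing all non-collapsed limits of $n$-manifolds with $\Ric\ge n-1$. Assume that a space belongs to $\mathcal C$ whenever it is both locally isometric and bi-Lipschitz homeomorphic to a member of $\mathcal C$. Then $\mathcal C$ contains a non-collapsed $\RCD(n-1,n)$ space which is not a non-collapsed Ricci limit space.
\end{corA}

If we give up the homeomorphism and one dimension, the same phenomenon occurs for the simplest singularities of Einstein limits.

\begin{thmA}[A flat example]\label{thm:C}
For every $n\ge6$ there is a compact flat orbifold $\hat X$, whose singularities are all of the form $\R^{n-4}\times(\R^4/\pm1)$, with a fixed point free isometric involution $\gamma$ such that:
\begin{enumerate}
\item $\hat X$ is a Gromov-Hausdorff limit of closed Ricci-flat $n$-manifolds;
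\item $\hat X/\gamma$ is a non-collapsed $\RCD(0,n)$ space, but not a non-collapsed Ricci limit space.
\end{enumerate}
\end{thmA}

Obstructions to approximating an Einstein orbifold by smooth \emph{Einstein} metrics were found by Biquard \cite{Biquard} and Ozuch \cite{Ozuch}. Theorem \ref{thm:C} excludes every approximation satisfying \eqref{eq:ric}. We do not know whether Theorem \ref{thm:A} holds for $n=4$, and we make no claim about collapsing sequences of manifolds of dimension larger than $n$.

The idea of Theorem \ref{thm:A} is easiest to see for $n=5$. We start from a metric of positive Ricci curvature on $\s^5$ with a conical singularity along a circle. Over two disjoint arcs of this circle, we replace the tip of the normal cone by a small punctured $\CP^2$, which we call a bubble. The size of the bubble tends to zero at the ends of each arc. In $X_+$ the two families of bubbles have the same orientation. In $X_-$ one of them is reflected, and no small ball can detect this. We can smooth $X_+$ by continuing the bubbles, at a tiny scale, along the two remaining singular arcs. In $X_-$, each remaining arc is surrounded by a hypersurface homeomorphic to $\CP^2\#\CP^2$. The Reifenberg theorem copies this hypersurface into any approximating manifold, where it must bound, and this is a contradiction.

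The bubble, and the idea of inserting it in a cone of small volume, are due to Perelman \cite{Perelman}. They were developed by Menguy \cite{Menguy}, Colding-Naber \cite{CN} and Reiser \cite{Reiser}, among others. The closest earlier example known to us is the five-dimensional limit space of \cite{CN}, which has at one point tangent cones over both $\CP^2\#\overline{\CP}{}^2$ and $\s^4$. The additional ingredient here is Proposition \ref{prop:variable}. It allows the size of the bubble to vary, and to vanish, along a singular set of any dimension while the Ricci curvature stays positive.

Section \ref{sec:prelim} collects known results and derives from them the bordism obstruction. In Section \ref{sec:main} we establish the curvature estimates and prove Theorem \ref{thm:A}. Theorem \ref{thm:C} is proved in Section \ref{sec:flat}.

\section{Preliminaries}\label{sec:prelim}

Manifolds in an approximating sequence are connected and without boundary. When compact spaces $M_i$ converge to $X$, we regard all of them as subsets of one compact metric space $(\mathcal Z,d)$ in which they converge for the Hausdorff distance.

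\subsection{Ricci limit spaces and $\RCD$ spaces}
We refer to \cite{EKS,DG} for the definition of $\RCD(K,n)$ spaces. Such a space is non-collapsed if its reference measure is $\HH^n$. We use the following standard facts.

\begin{theorem}[Comparison and convergence]\label{thm:facts}
\leavevmode
\begin{enumerate}
\item If closed $n$-manifolds $M_i$ satisfying \eqref{eq:ric} converge to a space $X$ of Hausdorff dimension $n$, then their volume measures converge weakly to $\HH^n$ \cite[Thm.~3.1, Thm.~5.9]{CC97}, and $X$ is a non-collapsed $\RCD(K,n)$ space \cite{DG}.
\item The first positive eigenvalue of a closed connected $n$-manifold with $\Ric\ge K$ and diameter at most $D$ is at least $c(n,K,D)>0$ \cite{LY}.
\item Let $M^n$ be closed with $\Ric\ge0$, and let $\gamma_{xx'}$ be the almost everywhere unique minimal geodesic from $x$ to $x'$. Then every Borel function $u\ge0$ satisfies the segment inequality \cite[Thm.~2.11]{CC96}
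\[
\int_{M\times M}\Big(\int_{\gamma_{xx'}}u\Big)dx\,dx'\le C(n)\diam(M)\vol(M)\int_Mu .
\]
\end{enumerate}
\end{theorem}

\begin{lemma}[The $\RCD$ condition is local]\label{lem:local}
A compact length space $X$ which is locally isometric to a compact non-collapsed $\RCD(K,n)$ space $X'$ is a non-collapsed $\RCD(K,n)$ space.
\end{lemma}

\begin{proof}
The local isometries preserve $\HH^n$. Minimal weak upper gradients are local, so $X$ is infinitesimally Hilbertian. The space $X'$ satisfies the strong entropic condition $\CD^e(K,n)$, that is, the entropy inequality holds along every Wasserstein geodesic \cite[Sec.~3]{EKS}. A Wasserstein geodesic between measures supported in $B_{R/10}(x)$ stays in $B_R(x)$, so $X$ satisfies the same condition locally. For geodesic spaces the local and global strong $\CD^e(K,n)$ conditions are equivalent \cite[Thm.~3.14]{EKS}. Hence $X$ is $\RCD^*(K,n)$ by \cite[Thm.~3.17]{EKS}, and $\RCD(K,n)$ by \cite{CM}.
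\end{proof}

\subsection{Topological stability of the smooth part}
We need a local form of the topological stability theorem of \cite[App.~1]{CC97}. It is known to experts, and we deduce it from the next two results by the gluing argument of Cheeger-Kister \cite{CK}. The first is the version of the Cheeger-Colding Reifenberg theorem given in \cite[Thm.~7.10]{CJN}. The second is the usual consequence of \cite[Thm.~5.1]{EK}.

\begin{theorem}[Reifenberg charts]\label{thm:reif}
There is $\delta_n>0$ with the following property. If $M^n$ is complete, $\Ric\ge-\delta_n$ and $d_{GH}(B_4(x),B_4(0^n))\le\delta_n$, then there is a map $u:B_1(x)\to\R^n$ with $u(x)=0$ and
\[
\tfrac12\, d(z,z')^{3/2}\le|u(z)-u(z')|\le\tfrac32\, d(z,z').
\]
\end{theorem}

\begin{theorem}[Edwards-Kirby]\label{thm:EK}
Let $U$ be a topological manifold with a metric, and let $O\subset U$ be an open neighbourhood of a compact set $L$. If open embeddings $h_i:O\to U$ converge uniformly to the inclusion, then for large $i$ there are homeomorphisms $H_i$ of $U$ which agree with $h_i$ on $L$ and converge uniformly to the identity.
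\end{theorem}

For the rest of this section, $X$ is a compact limit of closed $n$-manifolds $M_i$ satisfying \eqref{eq:ric}, and $\Omega\subset X$ is a non-empty open set on which the distance is locally that of a smooth $n$-dimensional Riemannian manifold.

\begin{proposition}[Local stability]\label{prop:stab}
Let $C\subset\Omega$ be compact. After passing to a subsequence, there are an open set $U$ with $C\subset U\subset\Omega$, a number $\eta>0$ and open embeddings $\varphi_i:U\to M_i$ such that
\begin{gather}
\sup_{x\in U}d(\varphi_i(x),x)\to0,\label{eq:close}\\
\{z\in M_i:d(z,C)<\eta\}\subset\varphi_i(U).\label{eq:onto}
\end{gather}
\end{proposition}

\begin{proof}
We first check that \eqref{eq:close} implies \eqref{eq:onto} for large $i$. Choose $\eta$ so that the closed $4\eta$-neighbourhood of $C$ in $X$ lies in $U$. Let $z\in M_i$ and $x\in C$ satisfy $d(z,x)<\eta$. A minimal geodesic from $\varphi_i(x)$ to $z$ has length less than $2\eta$. It therefore misses $\varphi_i(\{d(x,\cdot)=3\eta\})$, which contains the frontier of the open set $\varphi_i(B_{3\eta}(x))$. Hence $z\in\varphi_i(U)$.

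Next we construct the embeddings near one point $x\in\Omega$. Take $x_i\in M_i$ converging to $x$. After a fixed rescaling, $B_4(x)\subset\Omega$ and Theorem \ref{thm:reif} gives maps $u_i$ on $B_1(x_i)$ for large $i$. They are open by invariance of domain, and $|u_i|>1/8$ at distance $1/2$ from $x_i$. So their inverses $F_i$ are defined on $B_{1/8}(0^n)$, and they are uniformly bi-H\"older. A subsequence converges uniformly to an injective continuous map $F:B_{1/8}(0^n)\to\Omega$ with $F(0)=x$. This map is open, and $\varphi_i=F_i\circ F^{-1}$ satisfies \eqref{eq:close}.

By compactness, it remains to pass from two compact sets $C_1,C_2$ to their union. Let $\varphi_i:U_1\to M_i$ and $\psi_i:U_2\to M_i$ be the corresponding embeddings, and let $L\subset U_1\cap U_2$ be a compact neighbourhood of $C_1\cap C_2$. By the first paragraph, $\psi_i^{-1}\circ\varphi_i$ is defined on a fixed neighbourhood of $L$, and it converges to the inclusion. Replacing $\psi_i$ by $\psi_i\circ H_i$, with $H_i$ given by Theorem \ref{thm:EK}, we may assume that $\psi_i=\varphi_i$ on $L$. Choose open sets $C_l\subset U_l'\Subset U_l$ whose closures intersect inside the interior of $L$. The two maps then define a continuous map on $U_1'\cup U_2'$ satisfying \eqref{eq:close}. Suppose that $\varphi_i(x)=\psi_i(x')$ with $x\in U'_1$ and $x'\in U_2'$. Then $d(x,x')$ is uniformly small, so for large $i$ both points lie in $L$, and $x=x'$. The glued map is thus injective, hence an open embedding.
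\end{proof}

\subsection{A bordism obstruction}
We call a compact set $N\subset X$ a \emph{collared domain} if its frontier $E$ is a closed topological $(n-1)$-manifold and has an open neighbourhood $E\times\R\subset\Omega$, with $E=E\times\{0\}$, such that $N\cap(E\times\R)=E\times(-\infty,0]$. The interior of $N$ may contain singular points.

\begin{proposition}[Collared domains can be filled]\label{prop:bord}
Let $N$ be a collared domain with frontier $E$, and let $p:N\to Q$ be a continuous map to a closed manifold.
\begin{enumerate}
\item There is a compact topological $n$-manifold $P$ with $\partial P=E$ such that $p|_E$ extends to $P$ up to homotopy.
\item If $\Omega$ is orientable and $S=X\setminus\Omega$ satisfies $\HH^n(\{d(\cdot,S)\le\eta\})=o(\eta^2)$ as $\eta\to0$, then $P$ can be chosen orientable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complement of $E\times(-1,1)$ in $X$ is the disjoint union of two compact sets $A\subset N$ and $B\subset X\setminus N$. Proposition \ref{prop:stab} gives embeddings $\varphi_i$ near $E\times[-2,2]$. Put $C_i=\varphi_i(E\times(-2,2))$. Choose $\eta>0$ so small that
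\[
d\big(A,(X\setminus N)\cup (E\times[-\tfrac12,0])\big)>3\eta,\qquad d\big(B,N\cup (E\times[0,\tfrac12])\big)>3\eta,
\]
and that $C_i$ contains, for large $i$, all points of $M_i$ at distance less than $\eta$ from $E\times[-1,1]$. Let $A_i$ and $B_i$ be the sets of points of $M_i$ at distance less than $\eta$ from $A$ and from $B$. For large $i$ the open sets $A_i,B_i,C_i$ cover $M_i$, the first two are disjoint, and
\[
A_i\cap C_i\subset\varphi_i(E\times(-2,-\tfrac12)),\qquad B_i\cap C_i\subset\varphi_i(E\times(\tfrac12,2)).
\]
Hence $P_i=A_i\cup\varphi_i(E\times(-2,0])$ is the complement of the open set $B_i\cup\varphi_i(E\times(0,2))$. It is a compact manifold with boundary $\varphi_i(E)$, and $\sup_{P_i}d(\cdot,N)\to0$.

Since $Q$ is an absolute neighbourhood retract, $p$ extends to a neighbourhood of $N$ in $\mathcal Z$, and this neighbourhood contains $P_i$ for large $i$. The maps $p\circ\varphi_i|_E$ converge uniformly to $p|_E$, so they are eventually homotopic to it. We take $P=P_i$.

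(2) It suffices to show that $M_i$ is orientable for large $i$; compare \cite{BBP} for general results on orientability. Otherwise, along a subsequence, the orientation covers $\hat M_i$ are connected. They satisfy \eqref{eq:ric} and have diameter at most $4\diam M_i$. For small $\eta>0$ let
\[
\zeta=\min\{1,(\eta^{-1}d(\cdot,S)-1)_+\}.
\]
Apply Proposition \ref{prop:stab} to $\{x\in X:d(x,S)\ge\eta/2\}$. Along a further subsequence, the support of $\zeta$ in $M_i$ lies in an open set homeomorphic to an open subset of $\Omega$. The orientation cover is trivial over this set. The function equal to $\zeta$ on one sheet, to $-\zeta$ on the other and to zero elsewhere is Lipschitz and has mean zero. By Theorem \ref{thm:facts}(1), the upper limit of its Rayleigh quotient is at most
\[
\eta^{-2}\,\frac{\HH^n(\{d(\cdot,S)\le2\eta\})}{\HH^n(\{d(\cdot,S)>2\eta\})}.
\]
For small $\eta$ this contradicts Theorem \ref{thm:facts}(2).
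\end{proof}

Stiefel-Whitney classes are defined for topological manifolds, and those of $P$ restrict to those of $\partial P$. A cohomology class that extends over $P$ vanishes on the fundamental class of $\partial P$. In case (1) we therefore have
\begin{equation}\label{eq:sw}
\langle w_2(E)\,w_3(E)\,p^*\omega,[E]\rangle=0\qquad\text{for all }\omega\in H^{n-6}(Q;\Z_2).
\end{equation}
In case (2) we can also use the Pontryagin square $\mathfrak P:H^2(\cdot\,;\Z_2)\to H^4(\cdot\,;\Z_4)$. This is a natural operation which sends the reduction of an integral class $c$ to the reduction of $c^2$. For the boundary orientation of $E$ we obtain
\begin{equation}\label{eq:pont}
\langle\mathfrak P(w_2(E))\,p^*\omega,[E]\rangle=0\qquad\text{for all }\omega\in H^{n-5}(Q;\Z_4).
\end{equation}

\section{Proof of the main theorem}\label{sec:main}

In this section $n\ge5$, $k=n-4$ and $\delta=1/10$. The curvature formulas for warped products that we use can be found in \cite{Petersen}.

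\subsection{The bubble and the singular sphere}
We begin with a version of Perelman's bubble \cite{Perelman}, together with an auxiliary function.

\begin{lemma}[The bubble]\label{lem:bubble}
There is a complete Riemannian manifold $(W,g_W)$, diffeomorphic to $\CP^2$ minus a point, whose end is
\[
\big([\tfrac12,\infty)\times\s^3,\ ds^2+F(s)^2g_{\s^3}\big),
\]
and which has the following properties. Here $W_\ell$ denotes the compact set $W\setminus\{s>\ell\}$.
\begin{enumerate}
\item $F''\le0$, $\delta\le F'\le1/8$, and $F(s)=\delta s$ for $s\ge1$. In particular $F(s)\le\delta s$.
\item $\Ric_{g_W}>0$ on $W_{3/4}$.
\item There is a smooth function $v$ on $W$ with $\Delta v>0$ and $v=\sqrt s$ for $s\ge3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant orthonormal coframe of the unit sphere $\s^3$. For $0\le t\le1$ consider
\[
dt^2+A^2\sigma_3^2+B^2(\sigma_1^2+\sigma_2^2),\qquad A=\sin t,\quad B=\frac{\sin1}{\cosh(1/2)}\cosh\frac t2 .
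\]
This is a smooth metric on the Hopf disc bundle over $\s^2$, that is, on $\CP^2$ minus an open ball. The quotient $A/B$ increases to $1$, so $A\le B<1$. Moreover $A'B'/(AB)\le1/4$ and $0\le B'/B\le1/2$. The eigenvalues of the Ricci tensor (see \cite[Sec.~4]{CN}) are
\begin{align*}
-\frac{A''}A-2\frac{B''}B&=\frac12,\\
-\frac{A''}A-2\frac{A'B'}{AB}+2\frac{A^2}{B^4}&\ge\frac12,\\
-\frac{B''}B-\frac{A'B'}{AB}-\frac{B'^2}{B^2}+\frac{4B^2-2A^2}{B^4}&\ge-\frac34+2.
\end{align*}
The boundary is a round sphere. Its principal curvatures, multiplied by its radius, are $\cos1$ and $\frac12\sin1\tanh\frac12$. Both exceed $1/8$.

Choose a smooth function $F$ on $[1/3,\infty)$ which satisfies (1) and has $F''<0$ on $[1/3,1)$. Then $F(1/3)\ge\frac1{10}-\frac1{12}>0$, and $ds^2+F^2g_{\s^3}$ has positive Ricci curvature for $s<1$. Rescale the disc bundle so that its boundary has radius $F(1/3)$, and attach it at $s=1/3$. Since $F'(1/3)\le1/8$, the sum of the two outward second fundamental forms is positive definite. Under this condition Perelman's gluing theorem (\cite{Perelman}; see \cite{BWW} for a detailed proof) smooths the metric in an arbitrarily small neighbourhood of the interface, keeping the Ricci curvature positive. This gives (1) and (2).

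On the end we have $\Delta\sqrt s=s^{-3/2}(-\frac14+\frac32sF'/F)>0$. Let $v_0$ solve $\Delta v_0=1$ on $W_{3/4}$ with zero boundary values. For small $\eta>0$, the function $4/5+\eta v_0$ is larger than $\sqrt s$ near $s=1/2$ and smaller than $\sqrt s$ near $s=3/4$. A regularized maximum of these two strictly subharmonic functions gives $v$.
\end{proof}

We write the points of $\s^n\subset\R^{k+1}\times\R^4$ as $(\cos r\cdot y,\sin r\cdot\theta)$, or briefly as $(y,r,\theta)$, where $y\in\s^k$, $\theta\in\s^3$ and $0\le r\le\pi/2$. For $0\le\mu\le1/2$ put $\kappa=\mu/k$, $h=(1-\kappa)^{-2}g_{\s^k}$ and
\begin{gather*}
g=dr^2+V(r)^2h+f(r)^2g_{\s^3},\\
f(r)=\delta\sin r\,\big(1-\mu\sqrt{\sin r}\big),\qquad V(r)=\cos r\,\big(1-\kappa\sqrt{\sin r}\big).
\end{gather*}
The metric $g$ is smooth on $\{r>0\}$, including at $r=\pi/2$, and it is uniformly equivalent to the round metric. The square roots produce Ricci curvature at least of order $r^{-3/2}$ in all directions. This gain will absorb the errors caused by varying the size of the bubble.

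\begin{lemma}[The singular sphere]\label{lem:sphere}
If $\mu>0$ is small enough, then $\Ric_g\ge1$ on $\{r>0\}$.
\end{lemma}

\begin{proof}
For $r\le\pi/4$, with error terms uniform in $\mu$, we have
\begin{align*}
\frac{f'}f&=\cot r-\frac\mu2r^{-1/2}+O(\mu),&\frac{f''}f&=-1-\frac{3\mu}4r^{-3/2}+O(\mu/r),\\
\frac{V'}V&=-\tan r-\frac\kappa2r^{-1/2}+O(\mu),&\frac{V''}V&=-1+\frac\kappa4r^{-3/2}+O(\mu/r).
\end{align*}
The eigenvalues of $\Ric_g$ in the directions of $r$, $\s^k$ and $\s^3$ are respectively
\begin{align*}
-3\frac{f''}f-k\frac{V''}V&=n-1+2\mu r^{-3/2}+O(\mu/r),\\
-\frac{V''}V-3\frac{f'V'}{fV}+(k-1)\frac{(1-\kappa)^2-V'^2}{V^2}&=n-1+\frac{5\mu}{4k}r^{-3/2}+O(\mu/r),\\
-\frac{f''}f-k\frac{f'V'}{fV}+2\frac{1-f'^2}{f^2}&\ge n-1+\frac{198}{\sin^2r}+O(\mu r^{-3/2}).
\end{align*}
So $\Ric_g\ge n-1$ for $r\le r_0$, with $r_0>0$ independent of $\mu$. For $\mu=0$ the same formulas give $\Ric_g\ge n-1$ on all of $\{r>0\}$. Since $g$ depends smoothly on $\mu$ on the compact set $\{r\ge r_0\}$, the lemma follows.
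\end{proof}

We fix such a $\mu$. From now on, positive constants $c$ and $C$ may depend on $n$, $\mu$ and the bubble.

\subsection{Bubbles of variable size}
Let $\chi=\chi(s)$ be a smooth function on $W$, with values in $[0,1]$, which vanishes near $W_{1/2}$ and equals $1$ for $s\ge3/4$. For small $\eps>0$ define, on $W_2$,
\begin{align*}
F_\eps&=F+\chi\cdot\big(\eps^{-2}f(\eps^2s)-\delta s\big),\\
V_\eps&=1-\eps\kappa v+\chi\cdot\big(V(\eps^2s)-1+\eps\kappa\sqrt s\big).
\end{align*}
Let $g_\eps$ be the metric obtained from $g_W$ by replacing $F$ with $F_\eps$. These objects extend smoothly to $\eps=0$, and in every $C^m$ norm
\begin{equation}\label{eq:exp}
F_\eps=F-\eps\mu\delta\chi s^{3/2}+O(\eps^2),\qquad V_\eps=1-\eps\kappa v+O(\eps^2).
\end{equation}
For $s\ge1$ we have exactly
\begin{equation}\label{eq:match}
F_\eps(s)=\eps^{-2}f(\eps^2s),\qquad V_\eps(s)=V(\eps^2s).
\end{equation}

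\begin{lemma}[Constant size]\label{lem:frozen}
For small $\eps>0$, the metric $\bar G_\eps=V_\eps^2\,\eps^{-4}h+g_\eps$ on $\s^k\times W_2$ satisfies $\Ric\ge c\,\eps$.
\end{lemma}

\begin{proof}
The Ricci tensor of this warped product has no mixed terms. On unit vectors tangent to $\s^k$ it is at least
\[
-\frac{\Delta_{g_\eps}V_\eps}{V_\eps}-(k-1)\frac{|\nabla V_\eps|^2}{V_\eps^2}=\eps\kappa\,\Delta v+O(\eps^2)\ge c\,\eps .
\]
On $TW$ it equals $\Ric_{g_\eps}-kV_\eps^{-1}\Hess V_\eps=\Ric_{g_W}+O(\eps)$, which is at least $c$ on $W_{3/4}$.

For $3/4\le s\le2$ this tensor is diagonal. In the directions of $\s^3$ it is at least $2(1-F'^2)/F^2+O(\eps)\ge c$. In the radial direction, we use \eqref{eq:exp}, $F''\le0$ and $F\le\delta s$ to get
\[
-3\frac{F_\eps''}{F_\eps}-k\frac{V_\eps''}{V_\eps}\ge\frac94\,\eps\mu\,\frac{\delta s^{-1/2}}F-\frac{k\kappa}4\,\eps s^{-3/2}+O(\eps^2)\ge2\mu\eps s^{-3/2}+O(\eps^2).\qedhere
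\]
\end{proof}

Let $U\subset\s^k$ be open and let $a$ be a small positive smooth function on $U$. Put $\xi=\chi s\,\partial_s$. We define a metric $G_a$ on $U\times W_2$ by declaring the squared norm of $(Y,Z)\in T_y\s^k\times T_wW$ to be
\begin{equation}\label{eq:Ga}
V_\eps^2\,|Y|_h^2+a^2\,\big|Z+Y(\log a)\,\xi\big|_{g_\eps}^2,\qquad\text{where }\eps=\sqrt{a(y)} .
\end{equation}
If $r=a(y)s$, then $dr=a\,(ds+s\,d\log a)$. Hence, by \eqref{eq:match}, on $\{s\ge1\}$ the metric $G_a$ is exactly the pull-back of $g$ under
\begin{equation}\label{eq:glue}
(y,s,\theta)\longmapsto(y,a(y)s,\theta).
\end{equation}

\begin{proposition}[Variable size]\label{prop:variable}
For every $\Lambda$ there is $a_0>0$ with the following property. If $0<a\le a_0$ and
\begin{equation}\label{eq:adm}
a^m\,|\nabla^m\log a|_h\le\Lambda\,a^{3/4}\qquad\text{for }m=1,2,3,
\end{equation}
then $\Ric_{G_a}\ge1$ on $U\times W_2$.
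\end{proposition}

\begin{proof}
Fix $y_0\in U$ and put $\alpha=a(y_0)$. Use the coordinates $y=\exp_{y_0}(\alpha z)$ on $(\s^k,h)$, and let $\sigma(z)=\log(a/\alpha)$. The rescaled metric $\alpha^{-2}G_a$ is given by
\[
V_\eps^2\,\alpha^{-2}|Y|^2_h+e^{2\sigma}\,\big|Z+d\sigma(Y)\,\xi\big|^2_{g_\eps},\qquad\eps=\sqrt\alpha\,e^{\sigma/2}.
\]
Its coefficients are smooth functions of $z$, $w\in W_2$, $\sqrt\alpha$, $\sigma$ and $d\sigma$. They remain smooth and non-degenerate at $\alpha=0$, where $\alpha^{-2}h$ becomes $|dz|^2$. If we replace $\sigma$ by the zero function, we obtain $\bar G_{\sqrt\alpha}$.

Now $\sigma(0)=0$, and by \eqref{eq:adm} the derivatives of $\sigma$ of orders $1$, $2$ and $3$ at $z=0$ are at most $C\Lambda\alpha^{3/4}$. Along $\{z=0\}$, the $2$-jets of $\alpha^{-2}G_a$ and $\bar G_{\sqrt\alpha}$ therefore lie in a fixed compact set of jets of metrics, and they differ by at most $C(\Lambda)\alpha^{3/4}$. The Ricci tensor is a smooth function of the $2$-jet. By Lemma \ref{lem:frozen}, on $\{y_0\}\times W_2$ we get
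\[
\Ric_{G_a}\ge\alpha^{-2}\big(c\,\alpha^{1/2}-C(\Lambda)\,\alpha^{3/4}\big),
\]
and this is at least $1$ when $\alpha$ is small.
\end{proof}

\subsection{The two spaces}
Let $t=y_{k+1}$ be the last coordinate on $\s^k$, and put
\[
U_1=\{t>1/\sqrt2\},\qquad U_2=\{t<-1/\sqrt2\},\qquad S=\{|t|\le1/\sqrt2\}.
\]
For $0<\lambda\le1/100$ define
\[
a=\lambda b^4,\qquad b=(t^2-\tfrac12)_+ .
\]
On $U_1\cup U_2$ we have $|\nabla^m\log a|\le Cb^{-m}$ and $(a/b)^m\le\lambda b^3\le a^{3/4}$ for $m=1,2,3$. So \eqref{eq:adm} holds there.

We also need positive approximations of $a$. Fix a smooth non-decreasing function $\Theta$ with $\Theta=1/2$ on $[0,1/4]$ and $\Theta(x)=x$ for $x\ge1$. Let
\[
a_j=\eta_j\,\Theta(a/\eta_j),\qquad\eta_j=\lambda/j .
\]
Then $a_j$ is smooth on $\s^k$ and $0<a_j\le\lambda$. It equals $a$ where $a\ge\eta_j$, and it is at most $\eta_j$ elsewhere. Where $a<\eta_j/4$ it is constant. Where $a\ge\eta_j/4$ we have $a/2\le a_j\le4a$ and $|\nabla^m\log a_j|\le Cb^{-m}$, because the derivatives of $x\mapsto\log\Theta(e^x)$ are bounded. Hence $a$ and all the $a_j$ satisfy \eqref{eq:adm} with a constant $\Lambda$ independent of $\lambda$ and $j$. We fix $\lambda$ so small that Proposition \ref{prop:variable} applies and that all these functions are $1$-Lipschitz for $h$.

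Let $\tau(\theta)=(-\theta_1,\theta_2,\theta_3,\theta_4)$; note that $(y,r,\theta)\mapsto(y,r,\tau\theta)$ is an isometry of $g$. Write $W_2^\circ$ for the interior of $W_2$. We define the following Riemannian manifolds, each gluing being made along $\{1<s<2\}$.
\begin{itemize}
\item $M_j$ is the union of $(\{r>a_j(y)\},g)$ and $(\s^k\times W_2^\circ,G_{a_j})$, glued by \eqref{eq:glue} with $a_j$ in place of $a$.
\item $\Omega_+$ is the union of $(\{r>a(y)\},g)$ and $((U_1\cup U_2)\times W_2^\circ,G_a)$, glued by \eqref{eq:glue}.
\item $\Omega_-$ has the same pieces as $\Omega_+$, but over $U_2$ the gluing map is $(y,s,\theta)\mapsto(y,a(y)s,\tau\theta)$.
\end{itemize}
All of them are connected and have $\Ric\ge1$, and $M_j$ is closed. Let $X_\pm$ be the metric completion of $\Omega_\pm$.

To describe these completions, define $\pi_\pm:\Omega_\pm\to\s^n$ to be the inclusion on $\{r>a(y)\}$ and to send $(y,w)$ to $(y,a(y)\chi(s)s,\theta)$ on the other pieces. Here $\theta$ is replaced by $\tau\theta$ on the twisted piece, and $\{y\}\times W_{1/2}$ goes to the point with $r=0$ over $y$. Since $|\nabla a|\le1$, the metric \eqref{eq:Ga} is uniformly equivalent to $h+a^2g_W$. Hence $\pi_\pm$ is Lipschitz and extends to $X_\pm$.

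Through $\pi_\pm$ we regard $r$ as a function on $X_\pm$, and likewise $y$ and $t$ where $r<\pi/2$. The function $\rho=\max\{r,a(y)\}$ is Lipschitz. The same definitions give functions $\rho_j$ on $M_j$, with Lipschitz constants independent of $j$. Integrating over the four-dimensional fibres of $y$, we find
\begin{equation}\label{eq:vol}
\vol(\Omega_\pm\cap\{\rho\le\eta\})\le C\eta^4,\qquad\vol(\{\rho_j\le\eta\})\le C\eta^4 .
\end{equation}

\begin{lemma}[The singular set]\label{lem:sing}
The space $X_\pm$ is a compact length space, and $y$ identifies $X_\pm\setminus\Omega_\pm$ with $S$. The manifold $\Omega_\pm$ is orientable, and $\HH^n(\{d(\cdot,S)\le\eta\})\le C\eta^4$.
\end{lemma}

\begin{proof}
Let $x,x'\in\Omega_\pm$ satisfy $r\le1$, and let $y,\rho$ and $y',\rho'$ be the corresponding values. We claim that
\begin{equation}\label{eq:dist}
C^{-1}\big(d_h(y,y')+|\rho-\rho'|\big)\le d(x,x')\le C\big(d_h(y,y')+\rho+\rho'\big).
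\end{equation}
The first inequality holds because $\pi_\pm$ and $\rho$ are Lipschitz. For the second, move $x$ and $x'$ inside their fibres to the level $r=\min\{1,d_h(y,y')+\rho+\rho'\}$. Along a minimal geodesic from $y$ to $y'$ the function $a$ stays below this level. So the two points can be joined at this level by following the geodesic and then moving in $\s^3$.

The sets $\Omega_\pm\cap\{\rho\ge\eta\}$ are compact. A sequence leaving all of them has $\rho\to0$, so its $y$-coordinates accumulate only on $\{a=0\}=S$. Thus \eqref{eq:dist} shows that the completion is compact and adds a bi-Lipschitz copy of $S$. In particular $\HH^n(S)=0$, and the volume bound follows from \eqref{eq:vol} and $\rho\le Cd(\cdot,S)$. Finally, $\Omega_\pm$ is obtained from an open subset of $\s^n$ by attaching two disjoint orientable pieces, each along a connected open set. So it is orientable.
\end{proof}

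\begin{lemma}[Smoothing of $X_+$]\label{lem:conv}
The manifolds $M_j$ converge to $X_+$ in the Gromov-Hausdorff sense.
\end{lemma}

\begin{proof}
If $\eta_j<\eta$, the open sets $\{\rho_j>\eta\}\subset M_j$ and $\{\rho>\eta\}\subset\Omega_+$ are the same Riemannian manifold. They are $C\eta$-dense in $M_j$ and in $X_+$. Taking finite nets, we see that it suffices to prove $d_{M_j}(x,x')\to d(x,x')$ for all $x,x'\in\Omega_+$. Every curve in $\Omega_+$ eventually lies in $M_j$, so $\limsup_j d_{M_j}(x,x')\le d(x,x')$.

For the opposite inequality, let $B,B'\Subset\Omega_+$ be the balls of a small radius $\ell$ around $x$ and $x'$. Take $\eta$ so small that $\rho>2\eta$ on $B\cup B'$, and take $j$ with $\eta_j<\eta$. A minimal geodesic of $M_j$ from $B$ to $B'$ which meets $\{\rho_j\le\eta\}$ has length at least $c\eta$ inside $\{\rho_j\le2\eta\}$. The diameter and the volume of $M_j$ are bounded because $\Ric\ge1$. By \eqref{eq:vol} and the segment inequality, the pairs of endpoints of such geodesics have measure at most $C\eta^3$. For small $\eta$ this is less than $\vol(B)\vol(B')$. Hence some minimal geodesic from $B$ to $B'$ stays in $\{\rho_j>\eta\}$, and $d(x,x')\le d_{M_j}(x,x')+4\ell$ for all large $j$.
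\end{proof}

\begin{lemma}[Comparison of $X_+$ and $X_-$]\label{lem:compare}
The spaces $X_+$ and $X_-$ are locally isometric and bi-Lipschitz homeomorphic, and they have the same volume.
\end{lemma}

\begin{proof}
Let $T=t\cos r$ be the $(k+1)$-th Euclidean coordinate of $\s^n$, regarded as a Lipschitz function on $X_\pm$. We have $T>2/3$ on $U_1\times W_2^\circ$ and $T<-2/3$ on $U_2\times W_2^\circ$. Thus the parts of $\Omega_+$ and $\Omega_-$ where $T>-1/2$ are identical; call this identification $I$.

Let $\iota(y)=(-y_1,y_2,\dots,y_{k+1})$, which preserves $h$ and $a$. The formulas
\[
J(y,r,\theta)=(\iota y,r,\tau\theta),\qquad J(y,w)=(\iota y,w)\quad\text{on }U_2\times W_2^\circ,
\]
are compatible with the gluing maps. They define a Riemannian isometry $J$ between the parts of $\Omega_+$ and $\Omega_-$ where $T<1/2$.

Both $I$ and $J$ preserve $T$, so the volumes agree. Distances in $\Omega_\pm$ are infima of lengths of curves in $\Omega_\pm$, and short curves starting near $\{T\ge0\}$ stay in $\{T>-1/2\}$. Hence, for a fixed small $R$, the map $I$ extends to isometries between corresponding balls of radius $R$ centered in $\{T\ge0\}$. The same holds for $J$ and $\{T\le0\}$. So $X_+$ and $X_-$ are locally isometric.

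It remains to interpolate between $I$ and $J$. The map $\pi_\pm$ is a locally bi-Lipschitz homeomorphism from $\{|T|<1/2\}\subset X_\pm$ onto the corresponding band of the round sphere. Indeed, $g$ is uniformly equivalent to the round metric, and curves can be pushed off $\{r=0\}$, which has codimension four. On this band $J$ is the rotation $\mathcal R_\pi$, where $\mathcal R_\beta$ denotes the rotation by the angle $\beta$ in the plane spanned by the first axes of $\R^{k+1}$ and $\R^4$. These rotations preserve $T$. Choose a smooth function $\beta(T)$ equal to $0$ for $T\ge1/4$ and to $\pi$ for $T\le-1/4$. Then $x\mapsto\mathcal R_{\beta(T(x))}x$ is a diffeomorphism of the band. Together with $I$ on $\{T>1/4\}$ and $J$ on $\{T<-1/4\}$, it defines a locally bi-Lipschitz homeomorphism $X_+\to X_-$. By compactness this map is bi-Lipschitz.
\end{proof}

The main theorem now follows by computing one characteristic number.

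\begin{proof}[Proof of Theorem \ref{thm:A}]
Multiply all distances by $(n-1)^{-1/2}$, so that $\Ric_{M_j}\ge n-1$. Lemmas \ref{lem:compare} and \ref{lem:conv} give (1) and (2). By Theorem \ref{thm:facts}(1) and Lemma \ref{lem:local}, both spaces are non-collapsed $\RCD(n-1,n)$ spaces.

To prove (3), suppose that $X_-$ is a limit of complete $n$-manifolds satisfying \eqref{eq:ric}. These are eventually closed, since $X_-$ is compact. Consider
\[
N=\{r\le1,\ |t|\le3/4\}\subset X_-,\qquad p=\frac{(y_1,\dots,y_k)}{|(y_1,\dots,y_k)|}:N\to\s^{k-1}.
\]
As $3/4>1/\sqrt2$, the set $S$ lies in the interior of $N$. Near its frontier $E$, the set $N$ is a smooth domain with corners in $\Omega_-$. So $N$ is a collared domain.

Since $a$ depends only on $t$, we have $E=\s^{k-1}\times Y$, and $p$ is the first projection. The four-manifold $Y$ consists of the cylinder $\{r=1\}=[-\frac34,\frac34]\times\s^3$ and of the two fibres $\{r\le1\}$ over $t=\pm3/4$. Each of these fibres is a copy of $\CP^2$ minus a ball. One is attached by the identity of $\s^3$ and the other by the reflection $\tau$. Hence
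\[
E\cong\s^{k-1}\times(\CP^2\#\CP^2).
\]

The class $w_2(E)$ is the reduction of the sum $e$ of the two standard generators of $H^2(Y;\Z)$, and $\langle e^2,[Y]\rangle=\pm2$. Let $\omega\in H^{k-1}(\s^{k-1};\Z_4)$ be the class dual to a point. When $k=1$, this is the indicator function of one of the two points of $\s^0$. For any orientation of $E$,
\[
\langle\mathfrak P(w_2(E))\,p^*\omega,[E]\rangle=2\ne0\quad\text{in }\Z_4 .
\]
On the other hand, Lemma \ref{lem:sing} shows that Proposition \ref{prop:bord}(2) applies, so this number vanishes by \eqref{eq:pont}. This contradiction proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The class $\mathcal C$ contains $X_+$, and therefore it contains $X_-$.
\end{proof}

\begin{remark}
In $X_+$ the corresponding hypersurface is $\s^{k-1}\times(\CP^2\#\overline{\CP}{}^2)$, which does bound in $M_j$. This is consistent with Lemma \ref{lem:compare}: the homeomorphism constructed there rotates the middle part of $S$ out of $\{r=0\}$, so it does not preserve the metric singular set.
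\end{remark}

\section{An example among flat orbifolds}\label{sec:flat}

The Kummer construction provides Ricci-flat metrics on the $K3$ surface which converge to the flat orbifold $\T^4/\pm1$, where $\T^4=\R^4/\Z^4$; see \cite{LS,Donaldson}. We twist this orbifold over a surface, using the reflection $\tau(z)=(-z_1,z_2,z_3,z_4)$. The obstruction comes from the following computation.

\begin{lemma}[A non-bounding projective bundle]\label{lem:proj}
Let $B$ be a closed connected surface, and let $L\to B$ be a real line bundle whose class $e=w_1(L)$ satisfies $e^2\ne0$. Then the projective bundle $E_0=\mathbb P(L\oplus\R^3)$ has $w_2(E_0)\,w_3(E_0)\ne0$.
\end{lemma}

\begin{proof}
Let $u$ be the first Stiefel-Whitney class of the tautological line bundle. Then
\[
H^*(E_0;\Z_2)=H^*(B;\Z_2)[u]/(u^4+eu^3),
\]
and $e^2u^3$ is the non-zero class of degree five. The usual formula for the tangent bundle of a projective bundle gives
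\[
w(E_0)=w(B)(1+u)^3(1+u+e)=w(B)(1+e+eu+eu^2).
\]
Therefore
\[
w_2(E_0)=eu+e\,w_1(B)+w_2(B),\qquad w_3(E_0)=eu^2+e\,w_1(B)\,u .
\]
Classes of degree at least three on $B$ vanish, so the product is $e^2u^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $B$ be a flat Klein bottle. Since $B\cong\RP^2\#\RP^2$, there is a class $e\in H^1(B;\Z_2)$ with $e^2\ne0$. Let $\hat B\to B$ be the associated double cover, $\gamma_0$ its deck transformation, and $L$ the associated line bundle. Put
\[
\hat X=\hat B\times(\T^4/\pm1)\times\T^{n-6},\qquad\gamma=\gamma_0\times\tau\times\mathrm{id}.
\]
The involution $\gamma$ is isometric and has no fixed point. The space $\hat X$ is the limit of Ricci-flat product metrics on $\hat B\times K3\times\T^{n-6}$, which proves (1). The quotient $X=\hat X/\gamma$ is locally isometric to $\hat X$. By Lemma \ref{lem:local}, it is a non-collapsed $\RCD(0,n)$ space.

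Suppose that $X$ is a non-collapsed Ricci limit space. Let $N\subset X$ be the image of the set where the coordinate $z\in\T^4$ is at distance at most $1/4$ from the origin, and let $p:N\to\T^{n-6}$ be the projection. Then $N$ is a collared domain, with frontier
\[
E=\big((\hat B\times\RP^3)/(\gamma_0\times\tau)\big)\times\T^{n-6}=\mathbb P(L\oplus\R^3)\times\T^{n-6}.
\]
Let $\omega$ be the generator of $H^{n-6}(\T^{n-6};\Z_2)$. By Lemma \ref{lem:proj} we have $\langle w_2(E)w_3(E)p^*\omega,[E]\rangle\ne0$, which contradicts \eqref{eq:sw}.
\end{proof}

\begin{remark}
The $\RCD$ condition is preserved under quotients by compact groups of measure-preserving isometries \cite{GKMS}. Theorem \ref{thm:C} shows that the class of non-collapsed Ricci limit spaces is not preserved even by free isometric actions of $\Z_2$.
\end{remark}

\end{document}
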